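\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Ps}{\mathcal{P}}
\newcommand{\Os}{\mathcal{O}}
\newcommand{\Rs}{\mathcal{R}}
\newcommand{\Ks}{\mathcal{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\Sq}{\mathrm{Sq}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{tthm}{Technical theorem}
\newtheorem*{lm}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conv}{Convention}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Realizing the subalgebras $\A(n)$ of the Steenrod algebra}
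\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the subalgebra $\A(n)$ of the mod $p$ Steenrod algebra is the
cohomology of a finite spectrum whenever $n\le 2p-3$, and that $\A(3)$ is the
cohomology of a finite spectrum at every prime. For odd $p$, the spectrum
realizes a vector bundle of Steinberg representations on the moduli stack of
formal groups of height greater than $n$. We split this bundle off from a
product of lens spaces, checking the splitting at the additive formal group.
This removes the first obstruction to realizing it, and a vanishing line removes
the others.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}
Let $\A$ be the mod $p$ Steenrod algebra, and let $\A(n)\subset\A$ be the finite
subalgebra generated by $\beta,P^1,\dots,P^{p^{n-1}}$, or by
$\Sq^1,\dots,\Sq^{2^n}$ if $p=2$. Finite spectra whose cohomology is free over
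$\A(n)$ are basic objects in chromatic homotopy theory: they have type greater
than $n$, and their Adams spectral sequences have vanishing lines of small slope.
Mitchell \cite{Mitchell} constructed such spectra for all $p$ and $n$, and he
showed that $\A(n)$ itself extends to an $\A$-module. His spectra are free of very
large rank. The \emph{realization problem} for $\A(n)$ asks whether the rank can
be one. The Moore spectrum does this for $n=0$. Solutions are also known for
$n=1$, and for $n=2$ at the prime $2$; we know of none in the literature for
$n\ge3$.

Our main result solves the problem for every $n$ at all primes $p\ge(n+3)/2$, and
for $n=3$ at all primes.

\begin{theorem}\label{main}
Suppose that $n\le2p-3$, or that $p=2$ and $n\le3$. Then there is a finite
spectrum $X$ such that
\[ H^*(X;\F_p)\simeq\A(n) \]
as an $\A(n)$-module. In particular, $\A(3)$ is realized at every prime.
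\end{theorem}

At odd primes we obtain $X$ by prescribing its Brown--Peterson homology. Write
$I_{n+1}=(p,v_1,\dots,v_n)\subset BP_*$.

\begin{theorem}\label{odd}
Let $p$ be odd and $1\le n\le2p-3$. There is a finite $p$-local spectrum $X$ such
that $H^*(X;\F_p)$ is free of rank one over $\A(n)$ and $BP_*X$ is free of rank
$p^{n(n+1)/2}$ over $BP_*/I_{n+1}$. If $n\le p-2$, there is a map
$\Sigma^{2p^{n+1}-2}X\to X$ inducing multiplication by $v_{n+1}$ on $BP_*X$.
\end{theorem}

Thus $X$ behaves like a Smith--Toda complex $V(n)$ with coefficients in a
representation. The coefficients cannot be removed in general, since $V((p+1)/2)$
does not exist for $p\ge7$ \cite{Nave}.

We do not solve the problem for all pairs $(p,n)$. The first cases left undecided
are $\A(4)$ at the primes $2$ and $3$.

\subsection{Methods}
The idea comes from Mathew's computation of the homology of $\mathrm{tmf}$
\cite{Mathew}. He regards an even complex as a vector bundle on the stack of cubic
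curves. That stack has a special point, the cuspidal cubic, whose formal group is
additive. The fiber of the bundle there is mod $2$ homology, and by Nakayama's
lemma a map of bundles is an isomorphism as soon as it is one at that point. In
this way he matches the complex $DA(1)$ with a finite flat cover of the stack.

We have no complex to start from, so we begin with the bundle. Put $m=n+1$. Over
the stack of formal groups of height at least $m$, the kernel of the $m$th
Frobenius is a finite flat cover, and its ring of functions contains a subbundle
$W$ of rank $m$. Applying the Steinberg representation of $GL_m$ to $W$ gives a
bundle $M$. Its fiber at the additive formal group is the part of $\A(n)$
generated by the reduced powers, so a spectrum with $BP_*X\simeq M$ should realize
$\A(n)$.

Put $q=2p-2$. The obstructions to finding $X$ lie in Adams--Novikov filtrations
$q+2$, $2q+2$, and so on. A vanishing line, again read off from the fiber, disposes
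of all but the first when $n\le2p-3$. For the first we use the following.

\begin{tthm}
For every odd $p$ and every $n\ge1$, a shift of $M$ is a retract, in the derived
category of $BP_*BP$-comodules, of the Koszul complex associated with a product of
$m$ lens spaces $S^{2p^m-1}/\mu_p$.
\end{tthm}

We write down maps in both directions and evaluate the composite at the additive
formal group. The retraction need not come from a map of spectra. Its use is
illustrated by a familiar fact of algebra (cf.\ \cite{ADS}).

\begin{lm}
A representation of a group over $\F_p$ which is a summand of the reduction of an
integral representation lifts to $\Z/p^2$.
\end{lm}

Indeed, the obstruction class of a direct sum is the sum of the obstruction
classes. We apply the same reasoning to synthetic spectra, with the parameter
$\tau^q$ in place of $p$.

Section 2 collects what we need about comodules and synthetic spectra. Section 3
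constructs $M$ and computes its fiber, and Section 4 proves the technical theorem.
Section 5 builds $X$, and ends with a separate and shorter argument at the prime
$2$.

\subsection{Previous work}
At the prime $2$, Davis and Mahowald \cite{DM} realized $\A(1)$; for $\A(2)$, see
Bhattacharya--Egger \cite{BE} and the references there. At odd primes, $\A(1)$ is
realized by the smash product of $V(1)$ with a $p$-cell complex. This does not
suggest a general pattern, because $V(n)$ is hard to construct. Toda \cite{TodaV}
did so for $n\le3$ and $p>2n$, and a construction of $V(4)$ at the prime $1009$
appeared only recently \cite{V4}.

The link between $\A(n)$ and the Steinberg representation is due to Mitchell
\cite{Mitchell}, and Proposition~\ref{free} is a variant of his algebraic theorem.
J.~Smith constructed complexes that are free over $\A(n)$ by applying idempotents
of symmetric groups to smash powers; see \cite[App.~C]{Ravenel}. Our argument at
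$p=2$ is a direct application of Smith's method. We have not seen the case $n=3$
recorded, but it may be known to experts. The vanishing line is Adams's argument
\cite{Adams}. Obstruction theory by means of square-zero extensions of the
synthetic sphere is due to Pstr\k{a}gowski--VanKoughnett \cite{PV}. The product of
minors in Proposition~\ref{perfect} is familiar from Frobenius splitting
\cite{Knutson}.

\section{Comodules and synthetic spectra}

In this section we fix notation and record the general facts to be used.

\begin{conv}
Except in Lemmas~\ref{easy} and \ref{top} and in \S\ref{two}, the prime $p$ is odd
and spectra are $p$-local. We fix $n\ge1$ and put
\[ m=n+1,\qquad N=p^m,\qquad q=2p-2,\qquad c=qp^n. \]
The $v_i$ are the Araki generators, with $v_0=p$. We put $I=(v_0,v_1,\dots)$ and
$V=BP_*/I_m$.
\end{conv}

\subsection{The additive point}
By a comodule we mean a graded $BP_*BP$-comodule, and we abbreviate
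$\Ext^{s,t}_{BP_*BP}(BP_*,M)$ to $\Ext^{s,t}(M)$. Evenly graded comodules are
quasi-coherent sheaves on the $p$-local moduli stack $M_{FG}$ of formal groups.
Those killed by $I_m$ live on the closed substack $M_{FG}^{\ge m}$ of formal groups
of height at least $m$. A \emph{vector bundle} on $M_{FG}^{\ge m}$ will mean an
evenly graded comodule that is finite free over $V$.

The quotient $BP_*\to BP_*/I=\F_p$ classifies the additive formal group, and
$BP_*BP/I$ is the dual $\Ps_*=\F_p[\xi_1,\xi_2,\dots]$ of the algebra $\Ps$ of
reduced powers. So the \emph{fiber} $M/IM$ of a comodule is a $\Ps$-module. If $Y$
is a finite complex with even cells and $DY$ is its dual, the fiber of
$BP^*Y=BP_*DY$ is $H^*(Y;\F_p)$ with its usual action. The graded form of
Nakayama's lemma gives:

\begin{lemma}\label{nak}
A map of vector bundles on $M_{FG}^{\ge m}$ is an isomorphism if it is an
isomorphism on fibers. \qed
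\end{lemma}

Let $\B\subset\Ps$ be generated by $P^1,\dots,P^{p^{n-1}}$. By \cite{Milnor}, its
dual is
\[ \B_*=\F_p[\xi_1,\dots,\xi_n]/(\xi_l^{p^{m-l}}). \]
So $\dim\B=p^{\binom m2}$ and $\dim\A(n)=2^m\dim\B$. The top class $\theta\in\B$ is
the Milnor basis element dual to $\prod_l\xi_l^{p^{m-l}-1}$, and the top class of
$\A(n)$ is $\theta Q_0\cdots Q_n$. In a finite connected Hopf algebra the top class
spans the socle. Hence an element of a module which is not killed by the top class
generates a free submodule.

The degree of $\theta$ is $d=\sum_{l=1}^n2(p^l-1)(p^{m-l}-1)$, so
\begin{equation}\label{budget}
d+|v_1|+\dots+|v_n|=2np^m-2(p+\dots+p^n)\le2np^m-2p.
\end{equation}

\subsection{A vanishing line}

\begin{lemma}\label{line}
Let $M$ be a vector bundle on $M_{FG}^{\ge m}$ in nonnegative degrees whose fiber is
free over $\B$. Then $\Ext^{s,t}(M)=0$ for $t<sc$.
\end{lemma}

\begin{proof}
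The $I$-adic filtration of $M$ is finite in each degree. Its quotients are the
tensor products $(I^aV/I^{a+1}V)\otimes M/IM$, which are free over $\B$. For a
comodule killed by $I$, the groups $\Ext^{s,t}$ may be computed over $\Ps_*$.

So let $G$ be a $\Ps_*$-comodule of finite type, in degrees $\ge b$, that is free
over $\B$. Choose an isomorphism of $\B_*$-comodules $G\simeq\B_*\otimes G_0$. The
resulting projection $G\to G_0$ induces a map of $\Ps_*$-comodules
$G\to\Ps_*\otimes G_0$ whose composite to $\B_*\otimes G_0$ is the chosen
isomorphism. This map is therefore split injective over $\B$, and its cokernel $G'$
is again free over $\B$. The kernel of $\Ps_*\to\B_*$ begins with $\xi_1^{p^n}$, in
degree $c$, so $G'$ lies in degrees $\ge b+c$. Iterating gives an injective
resolution of $G$ whose $s$th term lies in degrees $\ge b+sc$.
\end{proof}

\subsection{Synthetic spectra}
Let $\Syn$ be Pstr\k{a}gowski's stable symmetric monoidal $\infty$-category of
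$BP$-synthetic spectra. We use the following facts from \cite[\S4]{Pst} and
\cite[\S9 and App.~A]{BHS}.

\begin{enumerate}
\item There are a functor $\nu$ from spectra to $\Syn$, invertible objects
$S^{a,b}=\Sigma^{a-b}\nu S^b$, and an element $\tau\in\pi_{0,-1}S^{0,0}$. Inverting
$\tau$ is an exact symmetric monoidal functor to spectra, left inverse to $\nu$.
The functor $\nu$ preserves cofiber sequences that are short exact on $BP_*$.
\item There is a $t$-structure, compatible with $\otimes$, in which
$C_k=S^{0,0}/\tau^k$ is the $(k-1)$-truncation of the unit. So the $C_k$ form a
tower of commutative algebras.
\item The derived category of bounded complexes of comodules that are finite free
over $BP_*$ embeds in $C_1$-modules, compatibly with tensor products. Here
$\nu Y/\tau$ corresponds to $BP_*Y$, and $\pi_{a,b}M=\Ext^{b-a,b}(M)$ for a comodule
$M$.
\item The unit is $\tau$-complete, and $\pi_{a,b}\nu BP=0$ for $b>a$.
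\end{enumerate}

By (3), $\pi_{a,b}C_1$ vanishes if $a<0$, if $b>2a$, or if $q\nmid b$. By (4),
$\pi_{a,b}S^{0,0}$ then vanishes if $a<0$ or $b>2a$.

\begin{definition}
Let $C$ be $S^{0,0}$ or some $C_k$. A \emph{finite complex} over $C$ is a $C$-module
built from finitely many cells $\Sigma^{a,b}C$. We call $a$ the \emph{dimension} of
the cell and $b$ its \emph{weight}. The complex is \emph{sparse} if all its weights
are divisible by $q$.
\end{definition}

Since $\pi_{a,*}C=0$ for $a<0$, the cells can always be attached in order of
nondecreasing dimension.

\begin{lemma}\label{sparse}
\begin{enumerate}
\item Base change from sparse finite complexes over $C_q$ to those over $C_1$ is
fully faithful, and every sparse cell structure over $C_1$ lifts to $C_q$.
\item Let $Y$ be a finite complex over $S^{0,0}$. If $\pi_{a,w}(Y/\tau)=0$ for all
$w\ge b$, then $\pi_{a,b}Y=0$.
\end{enumerate}
\end{lemma}

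\begin{proof}
The fiber of $C_q\to C_1$ is built from the $\Sigma^{0,-k}C_1$ with $0<k<q$. So
$\pi_{a,b}C_q\to\pi_{a,b}C_1$ is bijective whenever $q\mid b$, and (1) follows by
induction on cells. In (2), the map $\tau\colon\pi_{a,w+1}Y\to\pi_{a,w}Y$ is onto for
$w\ge b$, and these groups vanish for large $w$.
\end{proof}

\section{A vector bundle on $M_{FG}^{\ge m}$}

This section is algebraic. We construct the bundle $M$, show that its fiber is free
of rank one over $\B$, and exhibit a perfect pairing on that fiber.

\subsection{The Frobenius kernel}
Let $\Os=BP^*(\CP^{N-1})=BP_*[x]/(x^N)$, with $|x|=-2$. The coaction is given by
substituting the universal strict isomorphism of $p$-typical formal group laws for
$x$. The quotient $\overline{\Os}=\Os/I_m$ is the ring of functions on the kernel of
the $m$th Frobenius, a finite flat cover of $M_{FG}^{\ge m}$. From now on we usually
omit shifts of the internal degree from the notation.

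\begin{lemma}\label{kernel}
\begin{enumerate}
\item In $\Os$ we have $[p](x)=\sum_{j=0}^nv_ja_j(x)$, with
$a_j(x)\equiv x^{p^j}\pmod I$. In particular $[p](x)=0$ in $\overline{\Os}$.
\item The $V$-span $W\subset\overline{\Os}$ of $x,x^p,\dots,x^{p^n}$ is a subcomodule.
Its coaction matrix in this basis is unipotent and triangular.
\item There is a map of comodules $\int\colon\overline{\Os}\to V$ which on fibers
extracts the coefficient of $x^{N-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be the universal $p$-typical formal group law. Part (1) follows from
$[p](x)=\sum^Fv_jx^{p^j}$ and from $F(y,z)\equiv y+z\pmod{Iyz}$.

Modulo $I_m$, the law $F$ is additive in total degrees less than $N$. So the series
$\sum^Ft_ix^{p^i}$ and its inverse become additive polynomials modulo $(I_m,x^N)$.
One of these is the universal strict isomorphism, which gives (2).

For (3), let $\omega$ be the normalized invariant differential and put
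$\int f=\mathrm{Res}_{x=0}(f\omega/x^N)$. Residues and $\omega$ are preserved by
strict isomorphisms. In characteristic $p$, a strict change of coordinate multiplies
$x^N$ by a series congruent to $1$ modulo $x^N$. So $\int$ is a map of comodules. On
the fiber, $\omega=dx$.
\end{proof}

Put $\Rs=\overline{\Os}^{\otimes m}=V[x_1,\dots,x_m]/(x_i^N)$. We also write
$\int\colon\Rs\to V$ for the $m$th tensor power of $\int$.

\subsection{The Steinberg bundle}
Write the symmetric algebra of $W^{\oplus m}$ as $V[Z_{ij}]$, where $1\le i\le m$ and
$0\le j\le n$, and $Z_{ij}$ is the copy of $x^{p^j}$ in the $i$th summand. The
substitution $Z_{ij}\mapsto x_i^{p^j}$ is a map of comodule algebras
$V[Z_{ij}]\to\Rs$. The coaction multiplies the square matrix $Z$ on the right by a
unipotent triangular matrix. So
\[ \Delta=\det Z \]
is primitive. On the fiber, Milnor's formula \cite{Milnor} says that the operation
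dual to a monomial in the $\xi_l$ acts by taking its coefficient after the
substitution $Z\mapsto Z\Xi$, where
\[ \Xi_{ab}=\xi_{a-b}^{p^b}\qquad(0\le a,b\le n), \]
with $\xi_0=1$ and $\xi_l=0$ for $l<0$.

\begin{definition}
Let $\St\subset\F_p[Z_{ij}]$ be spanned by the products of $n(p-1)$ minors of $Z$ in
which, for each $1\le k\le n$, exactly $p-1$ factors are $k\times k$ minors from the
first $k$ rows. Define $\St'$ in the same way using the last $k$ rows. Put
\[ M=V\otimes\St,\qquad M'=V\otimes\St'. \]
\end{definition}

By the Cauchy--Binet formula, $M$ and $M'$ are subcomodules of $V[Z_{ij}]$. They are
vector bundles with fibers $\St$ and $\St'$. Each of these spaces has a basis indexed
by the semistandard tableaux of shape $(p-1)(n,n-1,\dots,1)$ with entries in an
$m$-element set \cite[\S8.1]{Fulton}. Weyl's dimension formula gives
\[ \dim\St=\dim\St'=p^{\binom m2}=\dim\B. \]

\subsection{The fiber}
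Both computations in this subsection rest on two observations, valid at any prime.

\begin{lemma}\label{easy}
\begin{enumerate}
\item In a product of minors of a matrix of indeterminates, the product of their main
diagonals occurs with coefficient $1$.
\item If $e_j\ge0$ and $\sum_{j<r}e_jp^j=p^r-1$, then $\sum_je_j\ge r(p-1)$, with
equality only if every $e_j$ is $p-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order monomials lexicographically, reading the matrix row by row. The leading term of
each minor is then its main diagonal, which gives (1). For (2), each carry in base
$p$ strictly lowers the sum of the digits.
\end{proof}

Let $\delta_k$ be the minor of $\Xi$ formed from its last $k$ rows and first $k$
columns.

\begin{lemma}\label{top}
For any prime $p$, the polynomial $\prod_{k=1}^n\delta_k^{p-1}$ is homogeneous and
contains $\prod_{l=1}^n\xi_l^{p^{m-l}-1}$ with coefficient $1$.
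\end{lemma}

\begin{proof}
Each minor of $\Xi$ is homogeneous. Expand the product with the $\Xi_{ab}$ treated as
indeterminates. Every monomial $\prod\Xi_{ab}^{e_{ab}}$ that occurs satisfies
\[ \sum e_{ab}=(p-1)\binom m2,\qquad
\sum(a-b)e_{ab}=(p-1)\sum_{l=1}^nl(m-l). \]
Suppose it specializes to $\prod\xi_l^{p^{m-l}-1}$. Then $e_{ab}=0$ for $a<b$, and
$\sum_be_{b+l,b}p^b=p^{m-l}-1$ for each $l\ge1$. By Lemma~\ref{easy}(2), the second
displayed equation forces $e_{ab}=p-1$ for all $a>b$. The first then forces
$e_{aa}=0$. The main diagonal of $\delta_k$ is the subdiagonal $a-b=m-k$, so this
monomial is the product of the main diagonals. Now apply Lemma~\ref{easy}(1).
\end{proof}

Write $\mathrm{nw}_k$, $\mathrm{ne}_k$ and $\mathrm{sw}_k$ for the $k\times k$ minors in
the upper left, upper right and lower left corners of $Z$. Put
\[ f=\prod_{k=1}^n\mathrm{nw}_k^{p-1}\in\St,\qquad
g=\prod_{k=1}^n\mathrm{ne}_k^{p-1}\in\St,\qquad
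g'=\prod_{k=1}^n\mathrm{sw}_k^{p-1}\in\St'. \]

\begin{proposition}\label{free}
We have $\theta f=g$. Hence $\St$ is free of rank one over $\B$, and $g$ spans its
socle.
\end{proposition}

\begin{proof}
By the Cauchy--Binet formula, the term of $\mathrm{nw}_k(Z\Xi)$ of highest degree in the
$\xi_l$ is $\mathrm{ne}_k(Z)\delta_k$. So the term of highest degree in $f(Z\Xi)$ is
$g\prod_k\delta_k^{p-1}$. By Lemma~\ref{top}, this degree is that of $\theta$, and
$\theta f=g$. Thus $f$ generates a free submodule, which is all of $\St$ by dimension.
\end{proof}

We now shift $M$ so that its generators lie in degrees between $0$ and $d$. By the
proposition, these degrees are divisible by $q$.

\begin{proposition}\label{perfect}
The pairing $\St\otimes\St'\to\F_p$ given by $y\otimes y'\mapsto\int\Delta^{p-1}yy'$ is
perfect.
\end{proposition}

\begin{proof}
The pairing is a map of comodules, so its adjoint $\St\to(\St')^\vee$ is $\B$-linear.
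The two sides have the same dimension. By Proposition~\ref{free} it suffices to show
that $g$ is not in the kernel.

The polynomial $\Delta^{p-1}gg'$ is homogeneous of degree $m^2(p-1)$ in the $Z_{ij}$. By
Lemma~\ref{easy}(2), applied to each row, the only monomial of that degree which maps
to $\prod_ix_i^{N-1}$ is $\prod_{i,j}Z_{ij}^{p-1}$. The main diagonals of $\Delta$, of
the $\mathrm{ne}_k$ and of the $\mathrm{sw}_k$ together contain each entry of $Z$ exactly
once. So $\int\Delta^{p-1}gg'=1$ by Lemma~\ref{easy}(1).
\end{proof}

\section{Splitting $M$ off from lens spaces}

We now prove the technical theorem. We construct maps from $M$ to a Koszul complex and
back, and identify their composite with the pairing of Proposition~\ref{perfect}.

\subsection{The Koszul complex}
Let $H$ be the hyperplane bundle on $\CP^{N-1}$, and let $T$ be the Thom space of
$H^{\otimes p}$. The sphere bundle of $H^{\otimes p}$ is the lens space
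$S^{2N-1}/\mu_p$. Using the dual of the zero section, define the synthetic spectrum
\[ K=\mathrm{cofib}\bigl(\nu DT\to\nu D\CP^{N-1}_+\bigr). \]
Then $K/\tau$ is the two-term complex of comodules $\Os\cdot U\to\Os$ which sends the
Thom class $U$ to the Euler class $[p](x)$. Hence
\[ \Ks=K^{\otimes m}/\tau=\Os^{\otimes m}\otimes\Lambda(U_1,\dots,U_m),
\qquad U_i\mapsto[p](x_i), \]
is a Koszul complex in homological degrees $0,\dots,m$.

\begin{lemma}\label{split}
The synthetic spectrum $K^{\otimes m}$ is a sum of finite complexes, each of which has
all its weights in one residue class modulo $q$.
\end{lemma}

\begin{proof}
It suffices to treat $K$, where this is the usual splitting of projective space (cf.\
\cite{MNT}). Let $\ell$ be a positive primitive root modulo $p$. Raising homogeneous
coordinates and fiber coordinates to the $\ell$th power gives self-maps $\psi$ of
$\CP^{N-1}_+$ and of $T$. They commute with the zero section and have degree $\ell^i$ on
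the $2i$-cell.

By induction on skeleta, a power of $\prod_{i=0}^N(\psi-\ell^i)$ is stably null on both
spaces. Group the factors according to $i$ modulo $p-1$. Different groups are comaximal
in $\Z_{(p)}[\psi]$, so we obtain idempotents that split both suspension spectra
compatibly. In each summand the cells have even dimensions, all congruent modulo $q$. Now
dualize and apply $\nu$.
\end{proof}

\subsection{Construction of two maps}
By Lemma~\ref{kernel}(1), the complex $\Ks\otimes V$ has zero differential, so it is the
sum of its terms. Its term in degree $0$ is $\Rs$. Its term in degree $m$ is also
isomorphic to $\Rs$ as a comodule. Indeed, the coaction multiplies $U$ by a power series
in the Euler class with constant term $1$, and the Euler class vanishes in
$\overline{\Os}$.

Let $u\colon BP_*\to V$ be the quotient map. Let $\delta\colon V\to BP_*[m]$ be the
composite, in the derived category, of the connecting maps of the exact sequences of
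comodules
\[ 0\to BP_*/I_j\xrightarrow{v_j}BP_*/I_j\to BP_*/I_{j+1}\to0,\qquad0\le j\le n. \]
Using the inclusion of the top term and the projection to the bottom term, we obtain
\[ \iota_0\colon\Rs\to(\Ks\otimes V)[-m]\xrightarrow{\delta}\Ks,\qquad
\pi_0\colon\Ks\xrightarrow{u}\Ks\otimes V\to\Rs. \]

\begin{lemma}\label{det}
On fibers, the comodule map $\pi_0\iota_0\colon\Rs\to\Rs$ is multiplication by $\pm\Delta$.
\end{lemma}

\begin{proof}
We may compute in the derived category of $BP_*$-modules. Resolve $V$ by the Koszul
complex $BP_*\otimes\Lambda(e_0,\dots,e_n)$ with $e_j\mapsto v_j$. Up to sign, $\delta$ takes
the coefficient of $e_0\cdots e_n$. For $y\in\Os^{\otimes m}$, the element
\[ y\prod_{i=1}^m\Bigl(U_i-\sum_{j=0}^na_j(x_i)e_j\Bigr) \]
is a cycle by Lemma~\ref{kernel}(1). It represents $yU_1\cdots U_m\in\Ks\otimes V$. Its
coefficient of $e_0\cdots e_n$ is $\pm y\det(a_j(x_i))$, and
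$\det(a_j(x_i))\equiv\det(x_i^{p^j})\pmod I$.
\end{proof}

\subsection{The splitting}

\begin{proposition}\label{retract}
A shift of $M$ is a retract of $\Ks$. Moreover, $M$ is a retract of $L/\tau$ for a sparse
finite complex $L$ over $S^{0,0}$.
\end{proposition}

\begin{proof}
Let $\iota$ be the composite $M\to\Rs\xrightarrow{\iota_0}\Ks$. Let $\pi$ be the composite of
$\pi_0$ with the comodule map
\[ \Rs\to\mathrm{Hom}_V(M',V),\qquad y\mapsto\Bigl(y'\mapsto\int\Delta^{p-2}yy'\Bigr). \]
Then $\pi\iota$ is a map of vector bundles on $M_{FG}^{\ge m}$. By Lemma~\ref{det}, on fibers
it is adjoint, up to sign, to the pairing of Proposition~\ref{perfect}. By Lemma~\ref{nak} it
is an isomorphism.

Shift $K^{\otimes m}$ by a sphere $S^{w,w}$ so that $\iota$ has degree zero. Let $L$ be the sum
of those summands in Lemma~\ref{split} whose weights are now divisible by $q$. The comodule
$M$ is concentrated in degrees divisible by $q$, as is $BP_*BP$. So $M$ admits no nonzero
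maps to the reductions of the other summands, and $\iota$ factors through $L/\tau$.
\end{proof}

\section{Construction of the spectra}

In this section we prove the theorems of the introduction. We first give a general
criterion for lifting a retract and verify it for $M$. We then compute the cohomology of
the resulting spectrum, construct its self-map, and treat the prime $2$.

\subsection{Lifting a retract}

\begin{proposition}\label{lift}
Let $M$ be a sparse finite complex over $C_1$. Suppose that:
\begin{enumerate}
\item $M$ is a retract of $L/\tau$ for a sparse finite complex $L$ over $S^{0,0}$;
\item whenever $M$ has a cell of dimension $a$ and weight $b$, we have
$\pi_{a-2,b+k}M=0$ for all $k\ge2q$.
\end{enumerate}
Then $M\simeq Y/\tau$ for a finite complex $Y$ over $S^{0,0}$ with the same cells.
\end{proposition}

\begin{proof}
By Lemma~\ref{sparse}(1), $M$ lifts to a finite complex $\widetilde M$ over $C_q$. The
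retraction lifts to maps $\iota\colon\widetilde M\to L/\tau^q$ and
$\pi\colon L/\tau^q\to\widetilde M$ with $\pi\iota\simeq\mathrm{id}$.

\smallskip
\emph{Step 1: gluing data for $\widetilde M$.}
The fiber $J$ of $C_{2q}\to C_q$ lies in degrees $[q,2q-1]$ of the $t$-structure. So the
multiplication on $J$ is null, and the map is a square-zero extension
\cite[Th.~7.4.1.26]{HA}. That is, $C_{2q}$ is the pullback of two maps of commutative algebras
\[ \partial,\partial_0\colon C_q\to E=C_q\oplus\Sigma J, \]
both of which are sections of the projection $\rho\colon E\to C_q$, and $\partial_0$ is the
trivial one. As a $C_q$-module, $J\simeq\Sigma^{0,-q}C_q$, since both are the
$(2q-1)$-truncation of $S^{0,-q}$.

Let $\mathcal D$ be the stable $\infty$-category of triples $\mathbf G=(G,G',h)$, where $G$ and
$G'$ are $C_q$-modules and $h\colon\partial^*G\simeq\partial_0^*G'$. Applying $\rho^*$ to $h$ shows
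that $G\simeq G'$. There is an exact functor
\[ \Phi\colon\Syn\to\mathcal D,\qquad\Phi Y=(Y/\tau^q,Y/\tau^q,\mathrm{can}). \]
Maps from $\Phi S^{a,b}$ to $\mathbf G$ are the elements of $\pi_{a,b}$ of the pullback
$G\times_{\partial_0^*G'}G'$. This has two consequences. First,
\begin{equation}\label{maps}
[\Phi S^{a,b},\Phi Y]=\pi_{a,b}(Y/\tau^{2q}).
\end{equation}
Second, the projection from the pullback to $G$ has fiber $\Sigma^{0,-q}G'$. So the obstruction
to lifting a class in $\pi_{a,b}G$ to a map $\Phi S^{a,b}\to\mathbf G$ lies in $\pi_{a-1,b+q}G$.

Now consider the composite
\[ h\colon\partial^*\widetilde M\xrightarrow{\partial^*\iota}\partial^*(L/\tau^q)
\xrightarrow{\mathrm{can}}\partial_0^*(L/\tau^q)\xrightarrow{\partial_0^*\pi}\partial_0^*\widetilde M. \]
Its base change along $\rho$ is $\pi\iota$, an equivalence. As an $E$-module, $E$ is an extension
of two shifts of $C_q$, so $\rho^*$ is conservative. Hence $h$ is an equivalence, and
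$\mathbf M=(\widetilde M,\widetilde M,h)$ is an object of $\mathcal D$.

\smallskip
\emph{Step 2: attaching the cells.}
Let $0=\widetilde M_0\to\widetilde M_1\to\dots\to\widetilde M_r=\widetilde M$ be the cell
filtration, in order of nondecreasing dimension. We construct finite complexes $Y_i$ and maps
$\Phi Y_i\to\mathbf M$ whose first component is $\widetilde M_i\to\widetilde M$. We start with
$Y_0=0$.

Given $Y_i$, let $\mathbf G$ be the cofiber of $\Phi Y_i\to\mathbf M$. Its first component is
$G=\widetilde M/\widetilde M_i$. Let the next cell have dimension $a$ and weight $b$. All cells of
$G$ have dimension at least $a$, so $\pi_{a-1,*}G=0$. Hence the bottom cell of $G$ lifts to a map
$\Phi S^{a,b}\to\mathbf G$. By \eqref{maps}, its boundary is a class
\[ \epsilon\in\pi_{a-1,b}(Y_i/\tau^{2q}). \]

The obstruction to lifting $\epsilon$ to $Y_i$ lies in $\pi_{a-2,b+2q}Y_i$. The cofiber of
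$Y_i/\tau\to M$ has only cells of dimension at least $a$, so
$\pi_{a-2,*}(Y_i/\tau)\simeq\pi_{a-2,*}M$. By hypothesis (2) and Lemma~\ref{sparse}(2), the
obstruction group vanishes.

Let $Y_{i+1}$ be the cofiber of a lift $S^{a-1,b}\to Y_i$ of $\epsilon$. Then $\Phi Y_{i+1}$ is the
pullback of $\mathbf M\to\mathbf G\leftarrow\Phi S^{a,b}$, since both are the cofiber of $\epsilon$.
It therefore maps to $\mathbf M$ with the required first component. Finally, take $Y=Y_r$.
\end{proof}

\subsection{Realization of $M$}
For the next three subsections, assume that $n\le2p-3$, or equivalently $m\le q$.

Ordering a basis of $M$ by degree filters $M$ by subcomodules with quotients $\Sigma^tV$, where
$0\le t\le d$ and $q\mid t$. Also, $V$ is obtained from $BP_*$ by successively coning off
$v_0,\dots,v_n$. So $M$ is a sparse finite complex over $C_1$. By \eqref{budget}, its cells have
dimension $b+j$ and weight $b$, where
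\begin{equation}\label{cells}
0\le j\le m,\qquad0\le b\le2np^m-2p.
\end{equation}

\begin{proposition}\label{realize}
There is a finite spectrum $X$ with $BP_*X\simeq M$ as a comodule.
\end{proposition}

\begin{proof}
Hypothesis (1) of Proposition~\ref{lift} is Proposition~\ref{retract}. For (2), write $k=2q+r$
with $r\ge0$. For a cell as in \eqref{cells}, the group in question is $\Ext^{s,t}(M)$, where
\[ s=k+2-j\ge2p+r,\qquad t=b+k<2np^m+2q+r. \]
Since $2np^m+2q\le2mp^m\le2qp^m=2pc$, we have $t<2pc+r\le sc$. The group vanishes by
Lemma~\ref{line} and Proposition~\ref{free}.

We obtain a finite complex $Y$ with $Y/\tau\simeq M$. Put $X=\tau^{-1}Y$. The dimension of each cell
of $Y$ is at least its weight, so $\pi_{a,w}(\nu BP\otimes Y)=0$ for $w>a$. The homotopy of
$\nu BP\otimes Y/\tau$ is $M$, concentrated on the diagonal $w=a$. By the long exact sequence for
$\tau$, reduction gives $\pi_{a,a}(\nu BP\otimes Y)\simeq M_a$, and
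\[ \tau\colon\pi_{a,w+1}(\nu BP\otimes Y)\to\pi_{a,w}(\nu BP\otimes Y) \]
is bijective for $w<a$. Inverting $\tau$ gives $BP_aX\simeq M_a$. The same argument applies to
$\nu(BP\wedge BP)\otimes Y$, so this identification respects the coaction.
\end{proof}

\subsection{The cohomology of $X$}
Let $BP/I_m$ be the usual quotient $BP$-module. It has one cell, of dimension
$\sum_{i\in A}(|v_i|+1)$, for each subset $A\subset\{0,\dots,n\}$. The Milnor primitives $Q_i$ are
$BP$-linear operations on $H\F_p$. The homotopy of $H\F_p\wedge_{BP}BP/I_m$ is free of rank one over
the exterior algebra on $Q_0,\dots,Q_n$, and $Q_0\cdots Q_n$ carries its top class to its bottom class.

\begin{proposition}\label{cohomology}
The module $H^*(X;\F_p)$ is free of rank one over $\A(n)$.
\end{proposition}

\begin{proof}
Each basis element of $M$, of degree $t$ say, gives a $BP$-module map $\Sigma^tBP\to BP\wedge X$. We
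extend it over $\Sigma^tBP/I_m$. The cells with $|A|=1$ present no obstruction, because $I_m$ kills
$M$. For $2\le|A|\le m\le q$, the obstruction lies in a degree congruent to $|A|-1$ modulo $q$, where
$M$ vanishes. The resulting maps give an equivalence of $BP$-modules between $BP\wedge X$ and a wedge
of $\dim\St$ shifts of $BP/I_m$.

Apply $H\F_p\wedge_{BP}-$, and regard $H_*(X;\F_p)=H^{-*}(DX;\F_p)$ as an $\A$-module. It has dimension
$2^m\dim\St=\dim\A(n)$. The image of $Q_0\cdots Q_n$ on it is the image of $BP_*X$, and this is
$M/IM=\St$ as a module over the reduced powers. By Proposition~\ref{free}, the top class
$\theta Q_0\cdots Q_n$ of $\A(n)$ acts nontrivially. So $H_*(X;\F_p)$ is free of rank one over $\A(n)$,
and so is its dual.
\end{proof}

\subsection{The self-map}

\begin{proof}[Proof of Theorem~\ref{odd}]
After Propositions~\ref{realize} and \ref{cohomology}, only the self-map remains. Assume $m\le p-1$
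and put $w=|v_m|=2p^m-2$. Multiplication by $v_m$ is a comodule endomorphism of $M$, so it is a class
in $\pi_{w,w}(Y^\vee\otimes Y/\tau)$. By Lemma~\ref{sparse}(1) it lifts modulo $\tau^q$. The obstruction
to lifting it to $Y^\vee\otimes Y$ lies in $\pi_{w-1,w+q}(Y^\vee\otimes Y)$.

By Lemma~\ref{sparse}(2) and the cell filtration of $Y$, it suffices to show that
$\pi_{b+j+w-1,\,b+w+k}M=0$ for every cell \eqref{cells} and every $k=q+r$ with $r\ge0$. This group is
$\Ext^{s,t}(M)$, where
\[ s=k+1-j\ge p+r,\qquad t=b+w+k<2mp^m+r\le pc+r. \]
It vanishes by Lemma~\ref{line}. Inverting $\tau$ gives the required map.
\end{proof}

\subsection{The prime 2}\label{two}
At $p=2$, and only in a small range, the standard representation is itself the cohomology of a
spectrum. We can then apply a Schur functor directly, following Smith. The cases $n\le2$ of
Theorem~\ref{main} are known \cite{DM,BE}, so we treat $n=3$. We work $2$-locally.

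\begin{lemma}
There is a finite spectrum $F$ whose cohomology is isomorphic, as an $\A$-module, to the span of
$w_j=x^{2^j}$, $0\le j\le4$, in $\F_2[x]/(x^{32})$, where $|x|=1$.
\end{lemma}

\begin{proof}
We use that $2\eta=0$ and $\nu\sigma=0$, and that the $2$-local stable stems vanish in dimensions $4$,
$5$, $12$ and $13$ \cite{Toda}. Start with $S^1\cup_2e^2$. Since $2\eta=0$, we can attach a $4$-cell by a
lift of $\eta$ on the $2$-cell.

The obstruction to lifting $\nu$ on the $4$-cell lies in $\pi_6(S^1\cup_2e^2)$. This group is built from
the stems $4$ and $5$, so we can attach an $8$-cell. The obstruction to lifting $\sigma$ on the $8$-cell
lies in $\pi_{14}$ of the $4$-skeleton. It projects to $\nu\sigma=0$ on the $4$-cell, and the other two
cells contribute the stems $12$ and $13$. So we can attach a $16$-cell.

Now $\Sq^{2^j}$ carries the class in degree $2^j$ to the class in degree $2^{j+1}$ for $j\le3$. All other
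actions of the generators $\Sq^{2^i}$ vanish for degree reasons.
\end{proof}

\begin{proposition}
A summand of $F^{\wedge10}$ has cohomology free of rank one over $\A(3)$.
\end{proposition}

\begin{proof}
All hook lengths of the partition $\lambda=(4,3,2,1)$ are odd. So the Young symmetrizer, with the column
antisymmetrizer applied last, is an odd multiple of an idempotent $e\in\Z_{(2)}[\Sigma_{10}]$. The action of
$\Sigma_{10}$ on $F^{\wedge10}$ yields a summand $X$ with
\[ H^*(X;\F_2)=e\cdot H^*(F;\F_2)^{\otimes10}. \]

This space is the reduction of the summand $e\cdot(\Z_{(2)}^5)^{\otimes10}$, which is a lattice in the
irreducible representation of $GL_5$ of highest weight $\lambda$. It therefore has dimension
$2^{10}=\dim\A(3)$. The lattice is saturated, so it contains the highest weight vector
\[ f=\bigotimes_{k=1}^4(w_0\wedge\dots\wedge w_{k-1}). \]
Here a wedge denotes the alternating sum of tensors, so $f$ is nonzero modulo $2$.

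The coaction on $H^*(F;\F_2)$ is given by the matrix $\Xi$ with $p=2$ and $m=5$. As in
Proposition~\ref{free}, the term of highest degree in the coaction on $f$ is
\[ \Bigl(\bigotimes_{k=1}^4(w_{5-k}\wedge\dots\wedge w_4)\Bigr)\cdot\delta_1\delta_2\delta_3\delta_4. \]
The dual of $\A(3)$ is $\F_2[\xi_1,\dots,\xi_4]/(\xi_l^{2^{5-l}})$. By Lemma~\ref{top}, the top class of $\A(3)$
does not kill $f$. So $f$ generates a free submodule, which is all of $H^*(X;\F_2)$ by dimension.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\begin{remark}
The bundle $M$ and its splitting exist for all $n$ at odd primes. The bound on $n$ comes from the
obstructions after the first, about which a retraction says nothing in general. At $p=2$, the solution
of the Hopf invariant one problem prevents us from adding a $32$-cell to $F$. We do not know whether
$\A(n)$ is realizable for all $n$ at any fixed prime.
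\end{remark}

\end{document}
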